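\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\def\R{\mathbf R}
\def\Z{\mathbf Z}
\def\n{\mathbf n}
\def\C{\mathcal C}
\def\epsilon{\varepsilon}
\def\div{\mathrm{div}}
\DeclareMathOperator{\df}{def}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Hypersurfaces with Affine Boundary]{Liouville Type Theorems for Area-Minimizing Hypersurfaces with Affine Boundary}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For $n\leq6$, we prove that a connected area-minimizing hypersurface of $\R^{n+1}$ bounded by an $(n-1)$-plane either has Euclidean volume growth, with a dimensional constant, or is the product of $\R^{n-2}$ with half of a helicoid or of a Thomsen surface. Nothing is assumed on its growth or topology. The statement fails for every $n\geq7$. We also show that the minimal surface equation in cylindrical coordinates, which is posed in the half space $\R^n_+$, has only affine solutions exactly when $n\leq6$.
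\end{abstract}

\maketitle

\section{Introduction}

An affine boundary is a strong constraint on a minimal hypersurface. Jiang, Wang and Zhu \cite{JWZ} proved that a minimal graph of linear growth over a half space is flat if its boundary value is affine, and they asked whether the growth condition is needed. Edelen and Wang \cite{EW} removed it in all dimensions, and Du, Mooney, Yang and Zhu \cite{DMYZ} treated anisotropic functionals. For capillary boundary conditions, see \cite{WWZ,ELZ}.

Such a graph is an area-minimizing hypersurface bounded by an $(n-1)$-plane, and the proofs depend on its lying in a half space. We study the Liouville problem without this restriction. Write
$$X=(x,y)\in\R^2\times\R^{n-1},\qquad r=|x|,\qquad L=\{x=0\}.$$
By a \emph{minimizing hypersurface bounded by $L$} we mean a connected, oriented, smooth, properly embedded hypersurface with boundary $L$ which minimizes area as an integral current. It need not be flat: White \cite{Wh} showed that half of Enneper's surface is an example. P\'erez \cite{Pe} proved that for $n=2$ this is the only non-flat example with quadratic area growth.

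Quadratic growth is not automatic, since a surface may wind around $L$ infinitely often. This happens for the surfaces $T_\alpha\subset\R^3$, $0\leq\alpha<\pi/2$, parametrized for $s\in\R$ and $t\geq0$ by
\begin{equation}\label{thomsen}
(\cos\alpha\sin s\sinh t,\ \ t\sin\alpha-\cos s\sinh t,\ \ s-\sin\alpha\sin s\cosh t).
\end{equation}
Here $T_0$ is half of a helicoid, and the others are halves of Thomsen's surfaces \cite{Th}. Our first theorem says that, up to dimension six, these surfaces account for all growth faster than Euclidean.

\begin{theorem}\label{main}
Let $2\leq n\leq6$ and let $M\subset\R^{n+1}$ be a minimizing hypersurface bounded by $L$. Then exactly one of the following holds.
\begin{itemize}
\item[(i)] The area of $M$ in every ball of radius $R$ is at most $C(n)R^n$.
\item[(ii)] Up to a similarity, $M=T_\alpha\times\R^{n-2}$ for some $\alpha\in[0,\pi/2)$.
\end{itemize}
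Conversely, every hypersurface in {\rm(ii)} is minimizing.
\end{theorem}

\begin{remark}
In particular the volume growth of $M$ has order $R^n$ or $R^{n+1}$. In case (i), each tangent cone at infinity is supported in a hyperplane, by \cite{HS}. We do not classify the hypersurfaces in (i).
\end{remark}

The theorem has a consequence for an equation in half space. For a function $f$ on $\R^n_+=\{(r,y);\ r>0\}$, the rotational graph $M_f=\{(r\cos f,r\sin f,y)\}$ is minimal exactly when
\begin{equation}\label{mse}
\div\left(\frac{r^2\nabla f}{\sqrt{1+r^2|\nabla f|^2}}\right)=0\quad\hbox{in }\R^n_+.
\end{equation}
For $n=2$ these are the $\theta$-graphs of Hoffman and White \cite{HW}. The next result prescribes neither the boundary values nor the growth of $f$. It also shows that the range of dimensions in Theorem \ref{main} is sharp.

\begin{theorem}\label{graph}
Let $f\in C^2(\R^n_+)$ be a solution of \eqref{mse} which is bounded on bounded sets. If $2\leq n\leq6$, then $f$ is an affine function of $y$.

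For every $n\geq7$ there is such a solution with cubic growth. The closure of its rotational graph is a minimizing hypersurface bounded by $L$ whose area in $B_R$ is at least $cR^{n+3}$ for large $R$. Thus Theorem \ref{main} fails for $n\geq7$.
\end{theorem}

\begin{remark}
Schwarz reflection turns $M_f$ into a properly embedded minimal hypersurface diffeomorphic to $\R^n$. For $n=2$, Theorem \ref{graph} therefore follows from the uniqueness of the helicoid, due to Meeks and Rosenberg \cite{MR}. Their proof and the theory of Colding and Minicozzi \cite{CM} behind it are two-dimensional.
\end{remark}

Let us outline the proof of Theorem \ref{main}. The density of $M$ at infinity may be infinite, so we cannot start from a tangent cone. Instead we cut $M$ into sheets, one for each turn around $L$, and show that among many sheets some are very flat. The delicate case is that of sheets almost parallel to $L$, where flatness has to be measured relative to the small angle with $L$. We treat it by harmonic approximation, in the spirit of De Giorgi and of Hardt and Simon \cite{HS}. The new ingredient is a competitor in which one sheet takes over the boundary from all the sheets above it (Lemma \ref{hand}).

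We then show that flatness persists at all larger scales, which gives a limit normal $\n$ not orthogonal to $L$. As in \cite{CM}, this rests on the sublinear growth of the gap between sheets. Finally we prove that $\nu\cdot e\geq0$ on $M$ for every $e\in L$ with $e\cdot\n>0$. Here we adapt the Liouville argument of Berestycki, Caffarelli and Nirenberg \cite{BCN}, with a Hardy inequality in place of their quadratic growth condition. It follows that $M$ splits off $\R^{n-2}$, and the remaining surface is found from its Weierstrass data. The example in dimension seven comes from barriers modelled on those of Bombieri, De Giorgi and Giusti \cite{BDG}.

Section 2 contains the flatness estimate and Section 3 the sign of $\nu\cdot e$. The main theorems are proved in Section 4. Calibrations and barriers are left to the appendices.

\section{Flatness Estimate}

We use the following notation.
\begin{itemize}
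\item[(i)] $B_\rho(X)$ is an open ball of $\R^{n+1}$ and $B_\rho=B_\rho(0)$. Both volume and area are written $|\cdot|$. The orthogonal projection of a vector $e$ to $L$ is $e^L$. The \emph{polar angle} of $X$ is that of $x$, and $H_t$ is the half hyperplane of polar angle $t$.
\item[(ii)] The \emph{deficit} of a set $E$ in a bounded open set $U$ is
$$\df(E,U)=P(E,U)-\inf\{P(E',U);\ E'\triangle E\Subset U\}.$$
It is lower semicontinuous under $L^1$ convergence. Inclusions between sets of finite perimeter hold up to null sets.
\item[(iii)] $\Omega$ is the universal cover of $\R^n\setminus\R^{n-2}$, with cylindrical coordinates $(s,\vartheta,w)$, base point $o=(1,0,0)$ and deck transformation $\sigma:\vartheta\mapsto\vartheta+2\pi$.
\item[(iv)] $c$ and $C$ are positive constants which may change from line to line. Subsequences are not relabelled.
\end{itemize}

In Sections 2 and 3 we assume $n\leq6$, and $M$, $M_i$ are minimizing hypersurfaces bounded by $L$ other than half hyperplanes. We rely on two classical results.

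\smallskip
\noindent(R1) (\cite{Sim,Gi}, $n\leq6$.) If $E$ minimizes perimeter in $B_\rho(p)$ and $p\in\partial E$, then $\partial E\cap B_{c\rho}(p)$ is a single smooth graph with $|A|\leq C/\rho$. Convergence of minimizers in $L^1$ is locally smooth. A minimizer in all of $\R^{n+1}$ is a half space, the empty set or the whole space.

\smallskip
\noindent(R2) (\cite{HS,Al}, all $n$.) Near a point of $L$, a minimizing $n$-current with boundary $L$ is either a smooth hypersurface with boundary, of multiplicity one, or a smooth hypersurface through $L$ with multiplicities $m$ and $m-1\geq1$ on the two sides. In the first case, minimizing currents with boundary $L$ which converge to it do so smoothly near that point.

\subsection{Sheets}
The linking number of a loop with $L$ equals its intersection number with $M$. Hence the polar angle has a continuous branch $\psi$ on $\R^{n+1}\setminus M$. This set is connected, because the two sides of $M$ are joined around $L$. Going around $L$ also shows that the one-sided limits of $\psi$ on $M$ are $\theta$ and $\theta+2\pi$, where $\theta\in C^\infty(M)$ is a branch of the polar angle. Let the unit normal $\nu$ point to the side of the larger limit.

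A rotation about $L$ adds a constant to $\psi$. The reflection $x_2\mapsto-x_2$ changes its sign, so every statement below has a \emph{mirror version}. Put
$$E_t=\{\psi<t\},\qquad S_t=M\cap\{t-2\pi<\theta<t\},\qquad G_t=\{\psi=t\}\subset H_t.$$
As currents, $\partial E_t=S_t+G_t$. The \emph{sheet} $S_t$ is a piece of $M$ and so is minimizing. This gives $\df(E_t,U)\leq2|G_t\cap U|$. The sets $G_{t+2\pi k}$ are disjoint, and therefore
\begin{equation}\label{sum}
\sum_{k\in\Z}\df(E_{t+2\pi k},B_\rho(X))\leq C\rho^n,\qquad P(E_t,B_\rho(X))\leq C\rho^n.
\end{equation}

If $\psi$ omits the value $t$ in a ball, then $E_t$ minimizes perimeter there. Its boundary is then a smooth piece of $M$ without boundary. It does not meet $L$, and $\theta$ varies on it by at most $2\pi$. Taking $t=\theta(p)+\pi$ and the ball $B_{r(p)}(p)$, we get $|A|\leq C/r$ on $M$.

The universal cover of $\R^{n+1}\setminus L$ consists of the pairs formed by a point and one of its polar angles. The lifts
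$$M^k=\{(X,\theta(X)-2\pi k);\ X\in M\setminus L\}$$
are disjoint and ordered, and each is locally a minimizing boundary. We identify $M\setminus L$ with $M^0$. We often apply the Harnack inequality to the difference of two disjoint minimal graphs.

Next we record an estimate for thin regions. Let $U\subset M\setminus L$ be open and $p\in U$. Let $u\geq0$ be continuous on $\overline U$, subharmonic in $U$ and zero on $\partial U\cap B_a(p)$. If $r\leq\delta$ on $U\cap B_a(p)$, then
\begin{equation}\label{thin}
u(p)\leq n(\delta/a)^2\sup_{U\cap B_a(p)}u.
\end{equation}
Indeed $\Delta_Mr^2\geq2$, so $a^{-2}(|X-p|^2+n\delta^2-nr^2)$ is a superharmonic barrier.

\begin{lemma}\label{unif}
There is $c>0$ such that $|B_\rho(X)\setminus E_t|\leq c\rho^{n+1}$ implies $\psi<t+4\pi$ in $B_{\rho/2}(X)$.
\end{lemma}

\begin{proof}
Let $\rho=1$, $t_k=t+1-2^{-k}$ and $\rho_k=\frac12+2^{-k-2}$. Let $\delta_k$ be the supremum of $r$ on $M\cap\{\theta>t_k\}\cap B_{\rho_k}(X)$. If $\theta(p)>t$, then $E_{\theta(p)+\pi}\supset E_t$. By (R1), $\delta_0$ is therefore small when $c$ is small.

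On $\{\theta>t_k\}$, the function $r\sin(\min\{\theta-t_k,\pi/2\})$ is locally the restriction of a convex function, hence subharmonic. Now \eqref{thin} gives $\delta_{k+1}\leq C8^k\delta_k^3$, so $\delta_k\to0$. Thus $\theta\leq t+1$ on $M\cap B_{1/2}(X)$.

Join a point of $B_{1/2}(X)$ to $E_t\cap B_{1/2}(X)$ by a segment missing $L$. Along it the polar angle varies by less than $\pi$, and $\psi$ jumps only between values at most $t+1+2\pi$. The claim follows.
\end{proof}

\subsection{Sheets Almost Parallel to the Boundary}
Write $F_k=E_{2\pi k}$. Let $D_\rho$ be a disc with any center in the hyperplane $\{x_2=0\}$, whose points we call $\xi$. Let $\C_\rho=D_\rho\times\{|x_2|<\rho\}$. We also write $\nu$ for the outer normal of $F_k$, which equals $e_2$ on $G_{2\pi k}$. The functions $x_2^\pm$ on $S_{2\pi k}$, extended by zero, are subharmonic on $M$ and vanish on $L$. Hence they satisfy the mean value inequality.

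\begin{lemma}\label{hand}
If $F_j\supset\{x_2<-h\}$ in $\C_{2\rho}$ and $h\leq\rho/2$, then
$$\sum_{k>j}\df(F_k,\C_\rho)+\int_{\partial F_j\cap\{x_2<0\}\cap\C_\rho}(1-\nu_2)\leq Ch^2\rho^{n-2}.$$
\end{lemma}

\begin{proof}
Let $\rho=1$ and $N=S_{2\pi j}\cap\{x_2<0\}\cap\C_2$. Take $\zeta(\xi)$ equal to $0$ on $D_1$ and to $\pi/2$ near $\partial D_2$, and put $\Phi(\xi,x_2)=(\xi,x_2\sin\zeta)$. Write $\nu=(\nu',\nu_2)$. The Jacobian $J$ of $\Phi$ on $N$ satisfies
$$J^2=\nu_2^2+|\nu'\sin\zeta-x_2\nu_2\cos\zeta\,\nabla\zeta|^2\leq1+x_2^2|\nabla\zeta|^2\leq1+Ch^2.$$
In $\C_1$, the current $\Phi_\#N$ is the set $Z$ of those $\xi$ for which the points just below $(\xi,0)$ lie outside $F_j$, oriented by $e_2$. In particular $|Z\cap D_1|=\int_{N\cap\C_1}\nu_2$.

The key point is that $Z\supset G_{2\pi k}\cap D_1$ for all $k>j$. Therefore, in $\C_1$, the current $M-N+\Phi_\#N$ contains the boundaries $\partial F_k$, $k>j$, as pieces whose masses add. Replace each of them by a competitor in $\C_1$. Since $M$ is minimizing,
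$$\sum_{k>j}\df(F_k,\C_1)+|N\cap\C_1|-|Z\cap D_1|\leq Ch^2|N|\leq Ch^2.\qedhere$$
\end{proof}

When $\partial F_k$ lies in a thin slab around $\{x_2=0\}$, we define its height function by
$$v_k(\xi)=\int(1_{F_k}-1_{\{x_2<0\}})\,dx_2,$$
where the integral is taken across the slab.

\begin{lemma}\label{height}
Suppose $\{x_2<-h\}\subset F_k\subset\{x_2<h\}$ in $\C_{2\rho}$ and $h\leq\rho/4$. Then:
\begin{itemize}
\item[(a)] $|Dv_k|(D_\rho)\leq Ch\rho^{n-1}$. Outside a subset of $D_\rho$ of measure at most $Ch^2\rho^{n-2}$, the section of $F_k$ over $\xi$ is $\{x_2<v_k(\xi)\}$.
\item[(b)] For $\zeta\in C^{1,1}_c(D_\rho)$,
$$\Big|\int v_k\Delta\zeta\Big|\leq C\Big(\sqrt{\rho^n\df(F_k,\C_\rho)}+h^2\rho^{n-2}\Big)\sup|\nabla\zeta|.$$
\item[(c)] On $\partial F_k\cap\C_{\rho/2}$ we have $x_2^\pm\leq C\rho^{-n}\int_{D_\rho}v_k^\pm+Ch^3\rho^{-2}$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $\rho=1$. Lemma \ref{hand} and its mirror version give $\int(1-\nu_2)\leq Ch^2$, where surface integrals are over $\partial F_k\cap\C_1$. The measure $Dv_k$ is the projection of $-\nu'$. A section with several boundary points has one at which $\nu_2<0$. These two facts prove (a).

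For (b), let $|\nabla\zeta|\leq1$ and $|t|\leq\frac14$. The shear $x_2\mapsto x_2+t\zeta$ produces a competitor, and its Jacobian on $\partial F_k$ is at most $1-t\nu_2\nu'\cdot\nabla\zeta+t^2/2$. Optimizing in $t$ gives $|\int\nu_2\nu'\cdot\nabla\zeta|\leq C\df(F_k,\C_1)^{1/2}$. Dropping the factor $\nu_2$ costs at most $Ch^2$.

Finally, by the divergence theorem and (a),
$$\int x_2^+\leq\int x_2^+\nu_2+Ch^3=|F_k\cap\C_1\cap\{x_2>0\}|+Ch^3\leq\int_{D_1}v_k^++Ch^3.$$
The mean value inequality and the mirror version give (c).
\end{proof}

The next lemma is a Harnack inequality for sheets which are attached to the boundary near the origin.

\begin{lemma}\label{harnack}
Suppose that $F_j\supset\{x_2<-h(1+|X|^2)\}$ with $h>0$, and that $\psi$ takes the value $2\pi j+15\pi/2$ in $B_1$. Then $F_{j+1}\subset\{x_2\leq Ch(1+|X|^2)\}$, where $C=C(n)$.
\end{lemma}

\begin{proof}
Otherwise there is a sequence of counterexamples, whose index we suppress, with
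$$m=\sup_{F_{j+1}}\frac{x_2}{1+|X|^2},\qquad h=o(m).$$
Choose $X\in F_{j+1}$ at which the quotient is at least $m/2$. Shrink by the factor $\max\{1,|X|\}$, and multiply $h$ and $m$ by it. The hypotheses persist, $F_{j+1}\subset\{x_2\leq m(1+|X|^2)\}$, and now $F_{j+1}\cap\overline{B_1}$ has a point with $x_2\geq m/2$. In particular $m\leq2$ and $h\to0$.

Let $Y\in B_1$ satisfy $\psi(Y)=2\pi j+15\pi/2$. Then $Y=(0,x_2,y)$ with $-2h\leq x_2<0$. We center all discs and dilations at $(0,y)$.

It is enough to find a scale $\rho$, comparable to $m$, such that the limit of $F_{j+1}/\rho$ is not $\{x_2<0\}$. Indeed, this limit contains $\{x_2<0\}$, and by Lemma \ref{hand} it is a minimizer in $\R^{n+1}$. So it is $\{x_2<c'\}$ with $0<c'\leq\infty$. Lemma \ref{unif} then gives $\psi(Y)<2\pi j+6\pi$, a contradiction.

If $m\not\to0$, we take $\rho=1$ and use that $F_{j+1}$ minimizes in $\{x_2>0\}$. Let $m\to0$ and write $v=v_{j+1}$. By Lemmas \ref{hand} and \ref{height}, $v/m$ converges in $L^1_{loc}$ to a non-negative entire harmonic function. This is a constant $c_0$, and $c_0>0$ by Lemma \ref{height}(c).

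Let $a(\rho)$ be the average of $v$ on $D_\rho$. Let $\beta(\rho)$ be the supremum of $x_2^-$ on $\partial F_j\cap\C_\rho$. We consider $\Lambda m\leq\rho\leq1$, where $\Lambda$ is large and fixed; then $\beta(\rho)\leq Ch$. Lemma \ref{hand} and Lemma \ref{height}(b), with radial $\zeta$, show that the averages of $v$ on two concentric discs inside $D_{\rho/2}$, of radii at least $\rho/16$, differ by at most
\begin{equation}\label{mean}
C(\beta(\rho)+m^2/\rho).
\end{equation}

We claim that, for some $c\in(0,1)$ independent of $\Lambda$,
\begin{equation}\label{depth}
a(\rho/8)\geq c_0m/2\quad\hbox{implies}\quad\beta(c\rho)\leq(1-c)\beta(\rho).
\end{equation}
Move the center by $\rho e_1/8$. The disc of radius $\rho/4$ about the new center contains $D_{\rho/8}$, and the one of radius $\rho/16$ lies in $H_0$. Since $v\geq-Ch$, \eqref{mean} shows that the average of $v$ on the smaller disc is at least $cm$. As $v\leq Cm$, Lemma \ref{height}(a) gives a subset of $H_0\cap D_{\rho/2}$ of measure $c\rho^n$, just above which $\psi<2\pi(j+1)$.

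On $H_0$ we have $\psi\in2\pi\Z$. So $\psi\leq2\pi j$ on this subset, and the subset is disjoint from the set $Z$ in the proof of Lemma \ref{hand}. That proof now yields
$$|\partial F_j\cap\{x_2<0\}\cap\C_{\rho/2}|\leq|Z\cap D_{\rho/2}|+Ch^2\rho^{n-2}\leq(1-c)|D_{\rho/2}|.$$
The mean value inequality for $x_2^-$ gives \eqref{depth}.

As long as the hypothesis of \eqref{depth} holds on $[\rho,1]$, we have $\beta(\rho')\leq Ch\rho'^{\,c}$ for $\rho'\in[\rho,1]$. Summing \eqref{mean} over dyadic scales, we get
$$|a(\rho/8)-a(1/8)|\leq Ch+Cm/\Lambda\leq c_0m/4.$$
By continuity the hypothesis holds down to $\rho=\Lambda m$. This is the required scale.
\end{proof}

\subsection{Flat Sequences}
Let $\Pi_i$ be hyperplanes with unit normals $\n_i$, signed distance functions $l_i$, and $\tau_i=|\n_i^L|>0$. Assume that their \emph{axes} $\Pi_i\cap L$ stay at bounded distance from the origin. We say that $(M_i,t_i)$ is \emph{flat along $\Pi_i$} if, for all $R,m,\epsilon>0$ and all large $i$, we have in $B_R$
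\begin{equation}\label{flat}
\psi_i>t_i+m\ \hbox{ where }l_i>\epsilon\tau_i,\qquad\psi_i<t_i-m\ \hbox{ where }l_i<-\epsilon\tau_i.
\end{equation}
We allow $\tau_i\to0$. Flatness is unaffected by bounded changes of $t_i$, of the logarithm of the scale, or of the origin in $L$.

Identify $\Pi_i$ isometrically with $\R^n$ and its axis with $\{s=0\}$, so that $o$ stays bounded and $\vartheta$ increases with the polar angle. The projection $X\mapsto x$ is linear on $\Pi_i$, its kernel is the axis, and $\tau_is\leq r\leq s$.

\begin{lemma}\label{multi}
Let $(M_i,t_i)$ be flat along $\Pi_i$.
\begin{itemize}
\item[(a)] Fix $\rho,m>0$ and a bounded sequence $z_i$ on the axes. For large $i$, $\psi_i$ takes all values of $[t_i-m,t_i+m]$ in $B_\rho(z_i)$. Conversely, if $\psi_i$ takes all values of $[t_i,t_i+2\pi]$ in a fixed ball, then the distance from this ball to the axis tends to zero.
\item[(b)] There are functions $u_i\to0$ in $C^\infty_{loc}(\Omega)$ such that $M_i$ contains the multigraph $\{\xi+\tau_iu_i(\xi)\n_i\}$. On it $\nu=\n_i+o(\tau_i)$, and $\gamma_i=u_i\circ\sigma-u_i>0$. A sequence $p_i\in M_i$ lies on the multigraph, over a compact subset of $\Omega$, if $|p_i|$, $|\theta(p_i)-t_i|$ and $1/\dist(p_i,\Pi_i\cap L)$ are bounded.
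\end{itemize}
\end{lemma}

\begin{proof}
The function $\theta$ is continuous on $L$, and near $z\in L$ the function $\psi$ takes all values in $(\theta(z),\theta(z)+2\pi)$. With \eqref{flat} this gives the first part of (a).

A point of the slab $\{|l_i|\leq\epsilon\tau_i\}$ can be moved to $\Pi_i$ by a translation along $L$ of length at most $\epsilon$, which does not change $x$. A convex subset of $\Pi_i$ missing the axis misses the polar angle opposite to that of any of its points. This gives the converse.

It also shows that, for $\xi\in\Pi_i$ at distance $s$ from the axis, $\psi_i$ omits in $B_{s/2}(\xi)$ each $t=t_i+O(1)$ which is opposite to the polar angle of $\xi$. For such $t$, $\partial E_t$ is a minimizing boundary in a slab of width $o(\tau_i)$. Near $\xi$ it is therefore a graph with all derivatives $o(\tau_i)$. These graphs describe $M_i^0$ in the lifted slab, so they fit together, and they are ordered by $t$. This proves (b).
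\end{proof}

\begin{proposition}\label{many}
Suppose that $\psi_i$ takes in $B_1$ all values of an interval $I_i$, and $|I_i|\to\infty$. Then a subsequence of $(M_i,t_i)$ is flat, for some $t_i$ in the middle third of $I_i$.
\end{proposition}

\begin{proof}
{\sl Step 1.} We choose a scale. Write $I_i=[a_i-10\pi,b_i+10\pi]$. Let $h_i(\rho)$ be the least $h\geq0$ such that, for some unit vector $e\perp L$,
$$\{X\cdot e<-h\}\subset E_{a_i}\subset E_{b_i}\subset\{X\cdot e\leq h\}\quad\hbox{in }B_\rho.$$
For $\rho\geq1$ we have $0<h_i(\rho)\leq\rho$. Choose $\rho_i\geq1$ at which $\rho^{-3/2}h_i(\rho)$ is at least half its supremum over $[1,\infty)$, and replace $M_i$ by $M_i/\rho_i$. With $\eta_i=h_i(1)$, we now have
\begin{equation}\label{scale}
h_i(\rho)\leq2\rho^{3/2}\eta_i\quad\hbox{for }\rho\geq1/\rho_i.
\end{equation}
The optimal vectors $e$ at scales $\rho$ and $2\rho$ differ by at most $Ch_i(2\rho)/\rho$. So, after a rotation about $L$,
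\begin{equation}\label{block}
\{x_2<-C\eta_i(1+|X|)^{3/2}\}\subset E_{a_i}\subset E_{b_i}\subset\{x_2\leq C\eta_i(1+|X|)^{3/2}\}.
\end{equation}

{\sl Step 2.} In any coordinates satisfying \eqref{block}, the following is impossible, and so is its mirror version:
\begin{equation}\label{forbid}
F_{k_i}\supset\{x_2<-o(\eta_i)\}\ \hbox{ on compact sets, with }2\pi k_i\in[a_i,b_i].
\end{equation}
Indeed, \eqref{block} would give $F_{k_i}\supset\{x_2<-o(\eta_i)(1+|X|^2)\}$. Lemma \ref{harnack}, with $2\pi j\in[b_i,b_i+2\pi)$, then gives $E_{b_i}\subset\{x_2\leq o(\eta_i)(1+|X|^2)\}$. Its mirror version gives the matching bound for $E_{a_i}$. Hence $h_i(1)=o(\eta_i)$, which is absurd.

{\sl Step 3.} We show that the rescaled sequence is flat, with $\tau_i\geq c\eta_i$. We take $t_i=2\pi k_i$ in the middle third of $I_i$.

{\sl Case 1: $\eta_i\geq c$.} By \eqref{sum} and the pigeonhole principle, we can choose $k_i$ so that the sets $F_{k_i+j}$, $j\in\Z$, all converge to the same minimizer $E$ in $\R^{n+1}$. By Lemma \ref{unif}, $\psi_i-t_i$ tends locally uniformly to $-\infty$ inside $E$ and to $+\infty$ outside. All values of $[t_i,t_i+2\pi]$ are taken in $B_1$, so $\partial E$ is a hyperplane which meets $L$. It does not contain $L$, since a rotation would then give \eqref{forbid}. Thus the sequence is flat along $\partial E$.

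{\sl Case 2: $\eta_i\to0$.} Consider the sheets with $2\pi k\in[a_i,b_i]$ in a fixed cylinder. Apart from the lowest one, their deficits have sum $O(\eta_i^2)$, by Lemma \ref{hand}. Their height functions are ordered and are $O(\eta_i)$. By the pigeonhole principle and Lemma \ref{height}(a), we can choose $k_i$ so that, on all compact sets, $F_{k_i}$ has deficit $o(\eta_i^2)$ and
$$v_{k_i+j}/\eta_i\to v\quad\hbox{in $L^1$ for every $j\in\Z$.}$$
By Lemma \ref{height}(b) the limit $v$ is harmonic, and by \eqref{block} it is affine. After a rotation about $L$ by an angle $O(\eta_i)$, we may assume $v=v(y)$; note that each new $F_k$ lies between two rotated old ones. If $v$ were constant, Lemma \ref{height}(c) would give \eqref{forbid} or its mirror version. So $v$ is not constant.

It remains to show that $\partial F_{k_i+j}$, stretched by $1/\eta_i$ in the $x_2$ direction, converges locally uniformly to the graph of $v$. This is flatness along $\{x_2=\eta_iv(y)\}$. Within distance $\lambda$ of $L\cap\{v=0\}$, the error is at most $C\lambda+o(1)$, by Lemma \ref{height}(c).

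We claim that every other point of $\{x_2=0\}$ is the center of a ball in which, for each $j$ and large $i$, $\psi_i$ omits a value $t$ with $|t-2\pi(k_i+j)|\leq8\pi$. This is clear for points off $L$. Let $z\in L$ with $v(z)>0$. By Lemma \ref{height}(c) and \eqref{block}, for each $\lambda>0$ and large $i$,
$$F_{k_i+j}\supset\{x_2<-C\eta_i(\lambda^2+|X-z|^2)\},$$
with $C$ independent of $\lambda$ and $j$. If $2\pi(k_i+j)+15\pi/2$ were taken in $B_\lambda(z)$ for infinitely many $i$, Lemma \ref{harnack} would give $v(z)\leq C\lambda^2$. This is false for small $\lambda$. The case $v(z)<0$ is the mirror version, and the claim is proved.

For an omitted value $t$, $\partial E_t$ is a minimal graph near the center of the ball. So its $L^1$ convergence after stretching is uniform. Each $F_{k_i+j}$ lies between two such sets, which finishes Case 2.

{\sl Step 4.} We show that $\rho_i$ is bounded, so that the original sequence is flat too. If $\rho_i\to\infty$, the axes approach the origin by Lemma \ref{multi}(a). The multigraph then winds around $L$ inside $B_\lambda$ with $r\geq c\lambda\tau_i$. So $h_i(\lambda)\geq c\lambda\eta_i$ for each fixed $\lambda$ and large $i$. For small $\lambda$ this contradicts \eqref{scale}.
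\end{proof}

\subsection{Persistence of Flatness}
For $p\in M\setminus L$ let $\tau(p)=|\nu(p)^L|$, and let $\Pi_p$ be the affine tangent hyperplane. If $\tau(p)>0$, put $d(p)=\dist(p,\Pi_p\cap L)$. Identify $\Pi_p$ with $\R^n$ as before, but now with $d(p)$ as the unit of length and with $p$ at $o$.

We call $p$ a \emph{spiral point} if $M$ contains a multigraph $\{\xi+\tau(p)u_p(\xi)\nu(p)\}$, in these units, over
$$\Omega_0=\{1/2<s<2,\ |\vartheta|<10\pi,\ |w|<1\},$$
with $u_p(o)=0$ and $\|u_p\|_{C^2}<1/100$. Its \emph{gap} is $g(p)=|u_p(\sigma o)|$. The gap is positive, because $\theta$ is single valued.

In a flat sequence, the points $q_i$ of the multigraph over $\xi=(s,\vartheta,w)$ are eventually spiral points. Locally uniformly in $\xi$, they satisfy
\begin{equation}\label{dict}
\tau(q_i)\sim\tau_i,\qquad d(q_i)\to s,\qquad g(q_i)\sim\gamma_i(\xi)/s\to0,
\end{equation}
where $\sim$ means that the ratio tends to one. The next lemma is a converse.

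\begin{lemma}\label{gap}
Let $p_i\in M_i$ be spiral points with $g(p_i)\to0$, $d(p_i)=1$ and $|p_i|$ bounded. Then $(M_i,\theta(p_i))$ is flat along $\Pi_{p_i}$.
\end{lemma}

\begin{proof}
It suffices to prove this along a subsequence. We suppress the index, and write $\tau=\tau(p)$ and $\Sigma$ for the multigraph. Choose $\xi=(1,\vartheta,0)$ with $|\vartheta|\leq\pi$ at which $r=1$. Let $q,q^\pm\in\Sigma$ lie over $\xi,\sigma^{\pm1}\xi$. By the Harnack inequality, $|q-q^\pm|=o(\tau)$.

{\sl Step 1.} Every lift $M^k$ passes within $o(\tau)$ of $q$. This holds for $|k|\leq1$. Assume it for some $k\geq1$. It is enough to show that $M^k$ passes within $o(\tau)$ of $q^+$, since then $M^{k+1}$ passes within $o(\tau)$ of $q$.

If this fails, the Harnack inequality shows that $M^k$ stays at distance $c\tau$ from the part of $\Sigma$ over a fixed disc $D$ about $\sigma\xi$. Take a smooth domain $\Omega'\Subset\Omega_0$ containing $\xi$ and $\overline D$. For $|\lambda|\leq c$, the implicit function theorem gives minimal graphs over $\Omega'\setminus D$ with boundary values $\tau u_p$ on $\partial\Omega'$ and $\tau(u_p+\lambda)$ on $\partial D$. They miss $L$, and their boundaries miss $M^k$. By the maximum principle they miss $M^k$. But they sweep out a ball of radius $c\tau$ about $q$, a contradiction. Negative $k$ are treated in the same way.

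{\sl Step 2.} Every value $t=\theta(p)+O(1)$ is eventually taken in $B_{10}(p)$. Otherwise $E_t$ minimizes there. By Step 1, $\partial E_t$ passes within $o(\tau)$ of $q$. Either it contains $\Sigma$, or it is disjoint from $\Sigma$ and follows it for two turns by the Harnack inequality. In both cases $\theta$ varies on $\partial E_t$ by more than $2\pi$, which is impossible.

{\sl Step 3.} By a diagonal argument, Steps 1 and 2 hold on ranges of $k$ and $t$ which slowly become infinite. Proposition \ref{many} gives $t^-<\theta(p)<t^+$ in this range such that $(M,t^\pm)$ are flat along hyperplanes $\Pi^\pm$, with parameters $\tau^\pm$.

By Step 1 and the Harnack inequality, both multigraphs are $o(\tau)$-close in $C^1$ to $\Sigma$ near $q$. Since $\tau(q)$ is comparable to $\tau$, so are $\tau^\pm$, and $\Pi^+$ and $\Pi^-$ are $o(\tau)$-close on compact sets. Their orientations agree by \eqref{flat}. The sets $E_t$ are nested, so $(M,\theta(p))$ is flat along $\Pi^+$.

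In particular $\tau u_p$ differs from an affine function by $o(\tau)$. Since $u_p$ and $Du_p$ vanish at $o$, interior estimates show that $\Pi^+$ is $o(\tau)$-close to $\Pi_p$.
\end{proof}

In a flat sequence, $\gamma_i/\gamma_i(o)$ subconverges to a positive harmonic function on $\Omega$.

\begin{lemma}\label{harm}
A positive harmonic function $\gamma$ on $\Omega$ is independent of $\vartheta$, and $\gamma(s,0,0)\leq C_0\gamma(o)$ for all $s\geq1$, where $C_0=C_0(n)\geq1$.
\end{lemma}

\begin{proof}
Let $\mu$ be the supremum of $\partial_\vartheta\log\gamma$ over all points and all such $\gamma$. The similarities of $\Omega$ act transitively, so by the Harnack inequality $\mu$ is finite and attained. For an extremal $\gamma$, the harmonic function $\mu\gamma-\partial_\vartheta\gamma\geq0$ has a zero. Hence $\gamma=e^{\mu\vartheta}f(s,w)$, where $f>0$ and $\Delta f+\mu^2s^{-2}f=0$. This implies
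$$\mu^2\int s^{-2}\zeta^2\leq\int|\nabla\zeta|^2\quad\hbox{for all }\zeta\in C_c^\infty(\R^n\setminus\R^{n-2}).$$
There is no such Hardy inequality in codimension two, so $\mu=0$. By reflection, every $\gamma$ is independent of $\vartheta$.

Thus $\gamma$ extends across the polar set $\R^{n-2}$ as a superharmonic function. So $\gamma(o)$ is at least the average of $\gamma$ on the ball of radius $4s$ about $o$. This average is at least $c\gamma(s,0,0)$.
\end{proof}

\begin{lemma}\label{curv}
There are $\kappa\in(0,1)$ and $C$, depending only on $n$, such that $d|A|\leq C\tau g^\kappa$ at every spiral point.
\end{lemma}

\begin{proof}
The quantity $\omega=d|A|/\tau=|D^2u_p(o)|$ is bounded on spiral points. So the supremum of $\omega/(g+\epsilon)^\kappa$ over the spiral points of $M$ is finite for $\epsilon\in(0,1)$. We show that it is bounded independently of $M$ and $\epsilon$.

Otherwise choose $M_i$, $\epsilon_i$ for which it tends to infinity, and $p_i$ at which half of it is attained. Then $g(p_i)\to0$ and $g(p_i)=o(\omega_i)$, where $\omega_i=\omega(p_i)$. After normalization, Lemma \ref{gap} applies. By \eqref{dict} and the choice of $p_i$, on compact subsets of $\Omega$ we have for large $i$
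$$|D^2u_i|\leq\frac{3\omega_i}{s}\Big(1+\frac{\gamma_i}{s\gamma_i(o)}\Big)^\kappa.$$
So $u_i/\omega_i$ subconverges smoothly to a harmonic function $u$ with $|D^2u(o)|=1$. Since $\gamma_i=o(\omega_i)$, the function $u$ is single valued.

Harnack chains bound the limit of $\gamma_i/\gamma_i(o)$ by a dimensional power of $(1+|\xi|^2)/s$. If $\kappa$ is small, it follows that
$$|D^2u|\leq Cs^{-5/4}(1+|\xi|)^{1/2}.$$
Integrating, we get $|u|\leq C(1+|\xi|)^{5/4}$. Hence $u$ extends harmonically to $\R^n$ and is affine, a contradiction.
\end{proof}

\begin{proposition}\label{chain}
There is $g_0=g_0(n)>0$ such that every spiral point $p$ with $g(p)\leq g_0$ starts a sequence of spiral points $p_0=p,p_1,\ldots$ with
\begin{gather*}
g(p_k)\leq2^{-k}g(p),\qquad2\leq d(p_{k+1})/d(p_k)\leq C,\\
|p_k-p|\leq Cd(p_k),\qquad|\theta(p_k)-\theta(p)|\leq1.
\end{gather*}
The normals $\nu(p_k)$ converge to a vector $\n$ which depends only on $M$, and
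\begin{equation}\label{normal}
|\nu(p)-\n|\leq C\tau(p)g(p)^\kappa\leq\tau(p)/2.
\end{equation}
In particular $\n^L\neq0$. For every $t$ and every $R_i\to\infty$, the sequence $(M/R_i,t)$ is flat along $\n^\perp$.
\end{proposition}

\begin{proof}
Let $\Lambda=4C_0$. Lemmas \ref{gap} and \ref{harm}, with \eqref{dict}, show the following for small $g_0$. The multigraph of $p$ extends along the segment from $o$ to $(\Lambda,0,0)$. The points over this segment are spiral points with $g\leq Cg(p)$. The last one, $p_1$, has $g(p_1)\leq g(p)/2$, and $d(p_1)/d(p)$ is close to $\Lambda$.

By Lemma \ref{curv}, $|D^2u_p|\leq Cg(p)^\kappa$ on the segment. There the polar angle of $\Pi_p$ is constant and $r\geq\tau(p)s$. Therefore
$$|\nu(p_1)-\nu(p)|\leq C\tau(p)g(p)^\kappa,\qquad|\theta(p_1)-\theta(p)|\leq Cg(p)^\kappa.$$
Iteration gives the sequence and \eqref{normal}.

Given $R_i\to\infty$, apply Lemma \ref{gap} to points $p_k$ with $d(p_k)$ comparable to $R_i$. It shows that $(M/R_i,t)$ is flat along hyperplanes whose normals tend to $\n$. By \eqref{flat} their distance to $p/R_i$ tends to zero, so they converge to $\n^\perp$. This property determines $\n$.
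\end{proof}

By Proposition \ref{many}, Lemma \ref{multi} and \eqref{dict}, we can fix $K=K(n)\geq4\pi$ with the following property. Call a ball \emph{rich} if $\psi$ takes in it all values of an interval $I$ of length $K$. If $B_\rho(z)$ is rich and $z\in L$, then there is a spiral point $p$ with
\begin{equation}\label{rich}
g(p)\leq g_0,\quad\rho/2\leq d(p)\leq2\rho,\quad|p-z|\leq4\rho,\quad\dist(\theta(p),I)\leq2\pi.
\end{equation}

\section{Monotonicity}

In this section $M$ is fixed and has a rich ball, so that $\n$ is defined. Constants may depend on $M$. Let $\ell(X)$ be the infimum of the radii of rich balls centered at $X$. The function $\ell$ is positive and $1$-Lipschitz. Also $\ell\geq r$, because a rich ball meets $L$. We first show that $M$ has bounded geometry at the scale $\ell$.

\begin{lemma}\label{large}
Let $X_i\in M$, $z_i=X_i^L$ and $R_i/\ell(X_i)\to\infty$. Then $((M-z_i)/R_i,\theta(X_i))$ is flat along $\n^\perp$.
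\end{lemma}

\begin{proof}
Suppose that $B_{\rho_i}(z_i)$ is rich with interval $I_i$, that $t_i\in I_i$ and that $R_i/\rho_i\to\infty$. We apply Proposition \ref{chain} to the point in \eqref{rich}, and then Lemma \ref{gap}. As in the preceding proof, this shows that
\begin{equation}\label{basic}
((M-z_i)/R_i,t_i)\ \hbox{ is flat along }\n^\perp.
\end{equation}
Use this with $\rho_i=3\ell(X_i)$. If $\theta(X_i)-t_i$ is bounded, we are done. By symmetry we may assume that it tends to $+\infty$.

Choose $\rho_i'$ with $\rho_i\ll\rho_i'\ll R_i$. By \eqref{basic}, it suffices to show that all $t\in[\theta(X_i)-K-1,\theta(X_i)-1]$ are eventually taken in $B_{\rho_i'}(z_i)$. Suppose that such a $t$ is omitted. Then $(E_t-z_i)/\rho_i'$ minimizes in $B_1$. Its limit has the origin on its boundary, because $\psi$ takes values on both sides of $t$ in $B_{\rho_i}(z_i)$. By \eqref{basic} the limit contains $\{X\cdot\n<0\}$. By the strong maximum principle, its boundary equals $\n^\perp$ near the origin. The convergence is smooth, so $\partial E_t$ meets $L$. This is impossible for an omitted value.
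\end{proof}

\begin{lemma}\label{path}
For $\delta,\epsilon>0$ there is $C$ with the following property. Every $X\in M$ with $r(X)\geq\delta\ell(X)$ is joined to a spiral point with $g\leq\epsilon$ by a path in $M$ along which the integral of $1/r$ is at most $C$.
\end{lemma}

\begin{proof}
Normalize $X=(1,0,0)$. Let $N_R$ be the component of $M\cap\{x_1>1/2\}\cap B_R(X)$ containing $X$. On it $|\theta-\theta(X)|<\pi/2$. Put
$$\mu(R)=\sup_{N_R}(x_1-1/2)\in[1/2,R+1].$$
If $r\leq R/(4\sqrt n)$ on $N_{2R}$, then $\mu(2R)\geq16\mu(R)$ by \eqref{thin}. For a large integer $J$, this cannot hold at all dyadic $R\in[2^J,2^{2J}]$. So for one such $R$ there is $p\in N_{2R}$ with $r(p)\geq cR$.

If $J$ is large, independently of $X$, then $p$ is a spiral point with $g(p)\leq\epsilon$. This follows from Lemma \ref{large}, Lemma \ref{multi}(b) and \eqref{dict}. The intrinsic $\frac14$-neighborhood of $N_{2R}$ lies in one sheet, so it has bounded area and bounded curvature. Hence it contains a path of bounded length from $X$ to $p$.
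\end{proof}

\begin{lemma}\label{geom}
Let $X_i\in M$. Translate along $L$ and rescale so that $X_i^L=0$ and $\ell(X_i)=1$. Along a subsequence there is $\rho>0$ such that the component of $M\cap B_\rho(X_i)$ through $X_i$ converges smoothly, up to the boundary, to a disc or a half disc. Moreover, either it is the only component, or $\nu(X_i)\to\n$.
\end{lemma}

\begin{proof}
Call the rescaled hypersurfaces $M_i$, and choose the branch with $\theta(X_i)\in[0,2\pi)$.

{\sl Case 1.} There are $Y_i\in M_i$, with $|Y_i|$, $|\theta(Y_i)|$ and $1/r(Y_i)$ bounded, whose distance to $M_i^1\cup M_i^{-1}$ tends to zero. Apply Lemma \ref{path} with a small $\epsilon$, and the Harnack inequality along the path. We obtain spiral points $p_i$ with the same properties and with $g(p_i)\leq\epsilon$. Near $p_i$, each of $M_i^{\pm1}$ is a single graph, namely the adjacent turn of the multigraph. Hence $g(p_i)\to0$.

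By Lemma \ref{gap} and \eqref{normal}, $(M_i,0)$ is flat along hyperplanes whose normals tend to $\n$. By Lemma \ref{multi}(a), $\ell\to0$ on bounded parts of the axes. So $X_i$ stays away from the axes, and Lemma \ref{multi}(b) gives the conclusion, with $\nu(X_i)\to\n$.

{\sl Case 2.} There are no such points. If $r(X_i)\geq c$, a ball of fixed radius about $X_i$ meets only the lift $M_i^0$, and (R1) applies. So let $X_i\to0$.

Let $F_k^\infty$ be the limits of the sets $F_k$, and let $E$ be their union. By \eqref{sum}, $E$ is a minimizer in $\R^{n+1}$. By Lemma \ref{large}, $F_0^\infty$ is asymptotic to $\{X\cdot\n<0\}$ at infinity. Hence $E=\{X\cdot\n<b\}$ with $-\infty<b\leq\infty$.

If $b<0$, the mirror version of Lemma \ref{unif} gives $\theta(X_i)\to\infty$, which is false. If $b=0$, Lemma \ref{unif} shows that $(M_i,t_i)$ is flat along $\n^\perp$ when $t_i\to\infty$ slowly. Then $\ell(X_i)\to0$, which is also false. So $b>0$, and Lemma \ref{unif} bounds $\psi_i$ from above near the origin. A lower bound follows in the same way.

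Thus the $M_i$ have bounded area near the origin, and they subconverge there to a minimizing current with boundary $L$. It has multiplicity one, since we are not in Case 1. Now (R2) gives the conclusion.
\end{proof}

Fix a unit vector $e\in L$ with $e\cdot\n>0$, and put $W=M\cap\{\nu\cdot e<0\}$. Constants may now depend on $e$ as well.

\begin{lemma}\label{slow}
Let $X_i\in W$ with $R_i=|X_i|\to\infty$ and $|\theta(X_i)|=O(\log R_i)$. Then $\ell(X_i)=o(R_i)$.
\end{lemma}

\begin{proof}
Proposition \ref{chain} gives spiral points $p_i$ with $\theta(p_i)$ bounded, with $|p_i|$ and $d(p_i)$ comparable to $R_i$, and with $g(p_i)\leq R_i^{-c}$. By \eqref{normal}, $d$ is comparable to $r$ at all spiral points with $g\leq g_0$.

Fix $\eta>0$. Let $p$ be a spiral point with $g(p)$ small, depending on $\eta$. By Lemmas \ref{gap} and \ref{harm}, the points $p^\pm$ over $\sigma^{\pm1}o$ are spiral points with
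$$g(p^\pm)\leq(1+\eta)g(p),\quad|p^\pm-p|\leq2d(p)g(p),\quad|\theta(p^\pm)-\theta(p)\mp2\pi|\leq1.$$
Take $\eta$ small and repeat this step $O(\log R_i)$ times, starting at $p_i$. The gaps remain below $R_i^{-c/2}$, and the total displacement is $o(R_i)$. We arrive at spiral points at which $\theta=\theta(X_i)+O(1)$.

By Lemma \ref{gap}, $(M/R_i,\theta(X_i))$ is flat along hyperplanes whose normals tend to $\n$. Since $X_i\in W$, Lemma \ref{multi}(b) forces $X_i/R_i$ to approach the axes. Lemma \ref{multi}(a) then gives the claim.
\end{proof}

\begin{proposition}\label{sign}
The set $W$ is empty.
\end{proposition}

\begin{proof}
{\sl Step 1.} We prove that every compactly supported Lipschitz function $f$ on $M$ which vanishes outside $W$ satisfies
\begin{equation}\label{hardy}
c\int_M\frac{f^2}{\ell^2}\leq\int_M\left(|\nabla f|^2-|A|^2f^2\right).
\end{equation}
Note that $f=0$ on $L$, because $\nu\cdot e=0$ there. Since $M$ is stable, an exhaustion gives a solution of $\Delta\varphi+|A|^2\varphi=0$ which is positive in $M\setminus L$ and zero on $L$. The right side of \eqref{hardy} equals $\int\varphi^2|\nabla(f/\varphi)|^2$.

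By Lemma \ref{geom}, $M$ is covered with bounded overlap by discs and half discs of size comparable to $\ell$, which are uniformly smooth after rescaling. On the discs $r$ is comparable to $\ell$, and on the half discs it is comparable to the distance to the boundary. By the interior and boundary Harnack inequalities, $\varphi/r$ varies by a bounded factor on each of these charts.

By Lemma \ref{path} and \eqref{normal}, each chart is joined by a chain of boundedly many charts to a disc of comparable size on which $\nu\cdot e>0$, and hence $f=0$. Apply to $f/\varphi$ the Poincar\'e inequality with weight $r^2$ along this chain. Each chart occurs in boundedly many chains, so summation gives \eqref{hardy}.

Now let $v=(\nu\cdot e)^-$. Since $\nu\cdot e$ is a Jacobi field, \eqref{hardy} with $f=v\zeta$ becomes
\begin{equation}\label{cacc}
\int_M\frac{v^2\zeta^2}{\ell^2}\leq C\int_Mv^2|\nabla\zeta|^2
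\end{equation}
for every compactly supported Lipschitz function $\zeta$.

{\sl Step 2.} By Lemma \ref{geom}, there is $c>0$ such that for all $X\in W$, with $\ell=\ell(X)$,
$$|M\cap B_{5c\ell}(X)|\leq C\ell^n\leq C\int_{B_{c\ell}(X)}\frac1r.$$
The Vitali covering lemma gives $|W\cap B_R|\leq C\int_{B_{CR}}r^{-1}\leq CR^n$ for $R\geq1$. By \eqref{cacc},
\begin{equation}\label{poly}
\int_{M\cap B_R}\frac{v^2}{\ell^2}\leq CR^{n-2}.
\end{equation}

{\sl Step 3.} For $\Lambda>1$ put
$$\Psi=\max\{|\theta|,\Lambda\log|X|\},\qquad I(T)=\int_{M\cap\{\Psi<T\}}\frac{v^2}{\ell^2}.$$
Lemma \ref{geom} gives $|\nabla\theta|\leq C/\ell$. Together with Lemma \ref{slow}, this shows that $|\nabla\Psi|\leq C/\ell$ on $W\cap\{\Psi\geq T_0(\Lambda)\}$, with $C$ independent of $\Lambda$. Take $\zeta$ in \eqref{cacc} to be a cutoff in $\Psi$ between $T$ and $T+1$. We obtain
$$I(T+1)\geq(1+c)I(T)\quad\hbox{for }T\geq T_0(\Lambda),$$
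with $c$ independent of $\Lambda$. On the other hand, \eqref{poly} gives $I(T)\leq C\exp((n-2)T/\Lambda)$. For large $\Lambda$ this forces $I\equiv0$.
\end{proof}

\section{Proof of Main Theorems}

\begin{proof}[Proof of Theorem \ref{main}]
A half hyperplane satisfies (i), so we exclude it. The domain of $\psi$ is connected. If there is no rich ball, the range of $\psi$ therefore has length at most $K(n)$. Then $M$ is covered by boundedly many sheets, and (i) follows from \eqref{sum}.

Suppose that there is a rich ball. By Proposition \ref{sign} and continuity, $\nu\cdot e\geq0$ for all $e\in L$ with $e\cdot\n\geq0$. Hence $\nu\cdot e=0$ for $e\in L\cap\n^\perp$. So $M=\Sigma\times\R^{n-2}$, where $\Sigma\subset\R^3$ is bounded by the vertical axis in the direction of $\n^L$. By the strong maximum principle, $\nu_3>0$ in the interior of $\Sigma$.

We first show that $\Sigma$ is periodic. On any other vertical line, $\psi$ increases by $2\pi$ at each crossing of $\Sigma$. By Proposition \ref{chain} it tends to $\pm\infty$ at the two ends. So the interior of $\Sigma$ is the graph of a function $u$ on the universal cover of $\R^2\setminus\{0\}$, and $\gamma=u\circ\sigma-u>0$.

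As a difference of two solutions, $\gamma$ satisfies $\div(a\nabla\gamma)=0$ with a symmetric matrix $0<a\leq\mathrm{Id}$. Testing with $\zeta^2/\gamma$ gives
$$\int\zeta^2a(\nabla\log\gamma,\nabla\log\gamma)\leq4\int|\nabla\zeta|^2.$$
The cover is conformally a plane, so we can let $\zeta\to1$ while the right side tends to zero. Thus $\gamma$ is a constant, and $\Sigma$ is invariant under the vertical translation by $\gamma$.

The quotient is an annulus with one boundary circle. On its end $\nu\to\n$, by Proposition \ref{chain} and Lemma \ref{multi}(b). So the end is bi-Lipschitz to a planar end, and the quotient is conformally $\{0<|z|\leq1\}$. Write $z=e^{iw}$ and $w=s+it$.

The Gauss map $G=(\nu_1+i\nu_2)/(1+\nu_3)$ may be taken holomorphic. It satisfies $|G|<1$ inside, and it maps the boundary to the unit circle with degree one. After rotations, $G=(z-b)/(1-bz)$ with $0\leq b<1$.

The end is complete and has finite total curvature. So the height differential $\phi(z)\,dw$ is meromorphic at $z=0$, by \cite{Os}. In $\{0<|z|\leq1\}$, $\phi$ has the same zeros as $G$. It is real on $|z|=1$, because the boundary is vertical. By reflection, $\phi$ is a real multiple of $(z-b)(1-bz)/z$. After scaling, the Weierstrass form $(\frac12(G^{-1}-G),\frac i2(G^{-1}+G),1)\phi\,dw$ is
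$$(-i\cos\alpha\sin w,\ \ i\cos w-i\sin\alpha,\ \ 1-\sin\alpha\cos w)\,dw,\qquad\sin\alpha=\frac{2b}{1+b^2}.$$
Integration gives \eqref{thomsen}, so (ii) holds.

The hypersurfaces in (ii) have volume growth of order $R^{n+1}$, so the two alternatives exclude each other. They are minimizing by Appendix \ref{A}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{graph}]
By Appendix \ref{A}, the closure $M$ of $M_f$ is a minimizing hypersurface bounded by $L$. The normal component of the rotation field $(-x_2,x_1,0)$ has one sign on $M$. This property passes to weak limits of rescalings.

Let $n\leq6$. In case (ii) of Theorem \ref{main}, the sign condition forces the limit normal to lie in $L$. So $\alpha=0$, and $f$ is an affine function of $y$.

In case (i), $M$ has a tangent cone at infinity. By (R2) it is a half hyperplane, or a hyperplane with positive multiplicities on both sides of $L$. The latter violates the sign condition. So $M$ has density $1/2$ both at the origin and at infinity. By the monotonicity formula it is a half hyperplane, and $f$ is constant.

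For $n=7$, Appendix \ref{B} gives a solution with $|f|\leq C(1+|X|)^3$. Regard it as a rotation invariant function on $\R^8$. For large $R$ it is at least $cR^3$ on a fixed fraction of $B_R$, and at most $-cR^3$ on another. By the Poincar\'e inequality,
$$|M_f\cap B_R|\geq\frac1{2\pi}\int_{B_R}|\nabla f|\geq cR^{10}.$$
For $n>7$ we extend $f$ trivially in the additional variables.
\end{proof}

\appendix

\section{Calibrations}\label{A}

Let $M$ be a leaf of an oriented minimal foliation of $\R^{n+1}\setminus L$. Assume that it has locally finite area in $\R^{n+1}$ and boundary $L$ as a current. Then $M$ is minimizing. Indeed, the unit normal $\nu$ of the foliation is divergence free. For a compactly supported $Q\in BV(\R^{n+1})$ we have $\int|Q|/r\leq\int|DQ|$, so a cutoff near $L$ gives $\int\nu\cdot DQ=0$. Thus $\nu$ calibrates $M$.

For fixed $t>0$, the first two components of \eqref{thomsen} describe an ellipse. After dividing $x_1$ by $\cos\alpha$, it becomes the circle with center $(0,t\sin\alpha)$ and radius $\sinh t$. Since $\cosh t>\sin\alpha$, these circles foliate the punctured plane. So $T_\alpha$ is a properly embedded multigraph with vertical period $2\pi$, and its vertical translates foliate the complement of the axis. Hence $T_\alpha\times\R^{n-2}$ is minimizing.

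Now let $f$ solve \eqref{mse} and be bounded on bounded sets. Testing with $f\zeta$, $\zeta\geq0$, gives
$$\int\zeta\,\frac{r^2|\nabla f|^2}{\sqrt{1+r^2|\nabla f|^2}}\leq\int r|f||\nabla\zeta|.$$
A cutoff near $r=0$ shows that $M_f$ has locally finite area. The boundary of $M_f\cap\{r>\epsilon\}$ converges to $L$, because $f$ is locally bounded. The rotations of $M_f$ foliate $\R^{n+1}\setminus L$, so $M_f$ is minimizing. It has multiplicity one, so its closure is smooth by (R2).

\section{A Solution of Cubic Growth}\label{B}

Let $n=7$. Write $X=(a,b)\in\R^4\times\R^4$ with $x=(a_1,a_2)$, and put
$$P=|a|^2-|b|^2,\qquad S=|X|^2,\qquad R=(1+S)^{1/2},\qquad Q=P-S/6.$$
Subscripts $NN$ denote the second derivative of a function in the direction $N$ of its own gradient. For a rotation invariant function $f$ on $\R^8$, equation \eqref{mse} reads
\begin{equation}\label{op}
\Delta f-(1-\mu)f_{NN}+\mu\frac{f_r}r=0,\qquad\mu=\frac1{1+r^2|\nabla f|^2}.
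\end{equation}
We first construct a supersolution for $\mu=0$, and then correct it near $L$.

{\sl Step 1: the level sets.} For $F=P-h(S)$, direct differentiation gives on $\{F=0\}$
\begin{gather*}
|\nabla F|^2=4(S+Sh'^2-2hh'),\qquad|\nabla F|^2(\Delta F-F_{NN})=-8\mathcal N(h),\\
\mathcal N(h)=(2S^2h''+5Sh'+h)+(-2h^2h''+7Sh'^3-13hh'^2).
\end{gather*}
The linear part of $\mathcal N$ multiplies $S^{-k}$ by $(2k-1)(k-1)$.

Fix a small $\epsilon>0$. Let $\chi$ be smooth and convex, with $\chi(t)=3$ for $t\leq3-\epsilon$ and $\chi(t)=t$ for $t\geq3+\epsilon$. Put
\begin{gather*}
\lambda=(\chi/3)^{2/3},\qquad B=3\lambda^{7/4},\\
h_0(S,t)=tS^{-1/2}-BS^{-3/4},\qquad h=h_0-\epsilon S^{-5/8}.
\end{gather*}
We claim that
\begin{equation}\label{super}
\mathcal N(h)\geq\tfrac3{32}\epsilon S^{-5/8},\qquad|\nabla F|^2\geq S.
\end{equation}
Where $h_0\leq0$, we have $h<0<h'$ and $h''<0$. All cubic terms are then non-negative, and the claim follows.

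Where $h_0>0$, put $z=BS^{-1/4}/t$, so that $(\lambda/S)^{1/4}\leq z<1$. Then $t^2S^{-3}\leq9z^{12}$, and
$$\mathcal N(h_0)=\tfrac18BS^{-3/4}\Big(1+\frac{8t^2q(z)}{S^3z}\Big),\qquad64q(z)=825z^3-1902z^2+1444z-360.$$
On $[0,\frac12]$, $[\frac12,\frac23]$ and $[\frac23,1]$, the cubic $q$ is at least $-6$, $-\frac16$ and $-\frac1{100}$ respectively. So $72z^{11}q\geq-\frac34$, and $\mathcal N(h_0)\geq BS^{-3/4}/32$. Passing from $h_0$ to $h$ changes the cubic terms by at most $C\epsilon S^{-5/8}(\lambda/S)^3$, which this absorbs for small $\epsilon$. Also $|h|\leq S/2$ in this region. This proves \eqref{super}.

{\sl Step 2: passing through the origin.} Let $h_*(S)=3(S^{-1/2}-S^{-3/4})$ and $S_0=(7/6)^4$. The function $h_*$ is concave for $S<(7/4)^4$, and
$$h_*'(S_0)=h_*(S_0)/S_0=3\cdot6^6/7^7>1/6.$$
So we can choose $S_2>S_1>S_0$ with $h_*-S/6$ increasing on $(0,S_2]$. Choose $m_0>0$ strictly between its values at $S_1$ and $S_2$. These choices do not depend on $\epsilon$.

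Put $m(t)=m_0(t/3)^{2/3}$ for $t\geq3-\epsilon$. For these $t$ and small $\epsilon$, we have $S/6+m>h$ when $S\leq S_1\lambda$, and
\begin{equation}\label{glue}
S/6+m(t)<h(S,t)\quad\hbox{at }S=S_2\lambda.
\end{equation}
Extend $m$ smoothly to $\R$ so that $m'>0$, $m$ is affine near its zero, $m(0)<-2S_2$, and \eqref{glue} holds for all $t$.

Let $\hat h=\max\{h,S/6+m\}$ for $S\leq S_2\lambda$, and $\hat h=h$ otherwise. We have
$$\partial_th=S^{-1/2}\big(1-\tfrac76\chi'(\lambda/S)^{1/4}\big),$$
which is comparable to $S^{-1/2}$ wherever $\hat h=h$. So $\hat h$ is strictly increasing in $t$, and the equation $P=\hat h(S,V)$ defines a continuous function $V$ on $\R^8$. Locally $V$ is the minimum of at most two smooth branches.

Near the origin, $V$ is an increasing affine function of $Q$. For all unit vectors $e$,
\begin{equation}\label{quad}
\Delta Q-Q_{ee}\leq-\tfrac13,\qquad\Delta Q+|Q_r|/r\leq-\tfrac13.
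\end{equation}
Elsewhere each branch satisfies, at the points where it equals $V$,
\begin{equation}\label{V}
\begin{gathered}
|\nabla V|\geq cR^2,\qquad|V_r|\leq CrR,\qquad\Delta V-V_{NN}\leq-cR^{-9/4},\\
D^2V=O(R^{7/2})\,N\otimes N+O(R).
\end{gathered}
\end{equation}
For the branch defined by $h$, we have $S\geq c$ and $|V|\leq CS^{3/2}$ at such points. Then \eqref{V} follows from \eqref{super} and implicit differentiation, using $|\partial_t^2h|\leq CS^{-3/4}$. For the branch $m^{-1}(Q)$ it follows from \eqref{quad}. Indeed, outside a compact set this branch is $3(Q/m_0)^{3/2}$, with $Q$ comparable to $S$.

We also have
\begin{equation}\label{order}
PS^{1/2}+cR^{-1/4}\leq V\leq CR^3.
\end{equation}
On the first branch this is clear from the formula for $h$. On the second, $V>0$, and \eqref{glue} gives $PS^{1/2}<V$; compactness and homogeneity supply the margin. Finally, the formula for $h$ shows that $V\leq-cR^3$ where $P\leq-S/2$ and $R$ is large.

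{\sl Step 3: the correction near $L$.} Let $\beta=1/12$, and put
$$\phi=r^\beta R^{-1/3}\leq R^{-1/4},\qquad f^+=\Lambda(V-\delta\phi).$$
Let $\mathcal L$ be the operator in \eqref{op}, with $\mu$ and the direction $N^+$ frozen at their values for a branch of $f^+$. The Hessian of $r^\beta$ is non-positive in the direction $N^+$, and its radial derivative is positive. Hence
$$\mathcal L\phi\geq\beta^2\frac\phi{r^2}-C\frac\phi{rR}.$$

Near the origin, \eqref{quad} gives $\mathcal LV\leq-c$. Elsewhere, for small $\delta$, we have $|\nabla(V-\delta\phi)|\geq cR^2$; where $r/R$ is small this is seen from the $y$ derivatives alone. Consequently
$$|N^+-N|\leq\frac{C\delta\phi}{rR^2},\qquad\mu R^{7/2}\leq C(\Lambda rR^2)^{\beta-2}R^{7/2}=C\Lambda^{\beta-2}\frac\phi{r^2},$$
where $N$ is the direction of $\nabla V$. With \eqref{V}, we obtain on all of $\{r>0\}$
$$\mathcal L(V-\delta\phi)\leq-cR^{-9/4}+C\delta\frac\phi{rR}-\big(\delta\beta^2-C\delta^2-C\Lambda^{\beta-2}\big)\frac\phi{r^2}.$$
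Since $\phi/R^2\leq R^{-9/4}$, the right side is negative if we take $\delta$ small and then $\Lambda$ large. So $f^+$ is locally a minimum of supersolutions.

{\sl Step 4: the solution.} The estimates \eqref{quad} and \eqref{V} remain true when $a$ and $b$ are interchanged. Hence $f^-=-\Lambda(V(b,a)-\delta\phi)$ is locally a maximum of subsolutions. By \eqref{order}, $f^-\leq\Lambda PS^{1/2}\leq f^+$.

Equation \eqref{mse} is the equation of minimal Killing graphs. It satisfies the comparison principle, it is solvable on small balls of $\R^7_+$ with continuous data, and bounded solutions obey an interior gradient estimate \cite{DLR}. Perron's method therefore gives a smooth solution $f$ on $\R^7_+$ with $f^-\leq f\leq f^+$. It satisfies $|f|\leq CR^3$, and $\pm f\geq cR^3$ where $\pm P\geq S/2$ and $R$ is large.

\end{document}
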